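\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\lcm}{lcm}

\title{A five-thirds bound on the set $A(A+1)$ over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finite set $A$ of integers determines at least $|A|^{5/3-o(1)}$ distinct products $a(b+1)$ with $a,b\in A$. For integer sets this improves the exponent $24/19$ that Jones and Roche-Newton obtained over the reals, and the more recent exponent $75/58$ of Zhi. The proof uses common divisors in place of incidence geometry.
\end{abstract}

\section{Introduction}

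The notations $Y\ll X$, $X\gg Y$ and $Y=O(X)$ mean that $|Y|\leq CX$ for a constant $C$, whose dependence on parameters may be shown by subscripts. The notation $X\gtrsim Y$ allows in addition a fixed power of $\log |A|$.

Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that a finite set $A$ of integers has either $|A|^{2-o(1)}$ sums or $|A|^{2-o(1)}$ products. A related problem is to bound from below a single set built from both operations. A basic example is
$$A(A+1)=\{a(b+1):a,b\in A\}.$$
For finite $A\subset\mathbb{R}$, the known bounds include
\begin{align}
|A(A+1)|&\gg |A|^{5/4} &&\text{(Garaev and Shen \cite{GS})},\\
|A(A+1)|&\gtrsim |A|^{24/19} &&\text{(Jones and Roche-Newton \cite{JRN})},\\
|A(A+1)|&\gtrsim |A|^{49/38} &&\text{(Stevens and Warren \cite{SW})},\\
|A(A+1)|&\gtrsim |A|^{75/58} &&\text{(Zhi \cite{Zhi})}.\label{eq:zhi}
\end{align}
All four rest on the Szemer\'edi--Trotter theorem. We know of no published bound on $|A(A+1)|$ stronger than (\ref{eq:zhi}), even for sets of integers.

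Over the reals the exponent $2-o(1)$ is false. This was shown by Roche-Newton, Schildkraut and Warren \cite{RSW}, who adapted the counterexample of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} to the real sum-product conjecture. These constructions need number fields of growing degree, and they leave the integer problem open. Our result concerns that case.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ and every finite set $A\subset\mathbb{Z}$ we have
$$|A(A+1)|\gg_\epsilon |A|^{5/3-\epsilon}.$$
\end{theorem}

This raises the exponent for integers from $1.293\ldots$ to $1.666\ldots$, but it falls short of the expected value $2$. The proof relies on divisibility, and gives no new bound for arbitrary subsets of $\mathbb{R}$ or $\mathbb{F}_p$.

Section \ref{sec:prelim} sets up the argument. Sections \ref{sec:short} and \ref{sec:dense} treat its two cases, and the latter ends with the proof of Theorem \ref{thm:main}.

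\section{Preliminary results}\label{sec:prelim}

If $A(A+1)$ is small then the equation $a(b+1)=a'(b'+1)$ has many solutions. We play two facts about these solutions against each other. The numerator and denominator of $a/a'$ divide elements of $A$ and of $A+1$, so these sets have large popular divisors. On the other hand, a common divisor of $a+1$ and $a'+1$ must be smaller than the height of $a/a'$. A contradiction arises once we can fix a popular divisor and still have many solutions left.

Averaging common divisors over pairs, as we do below, is a form of the Johnson bound \cite{Johnson} from coding theory. It goes back in arithmetic at least to Lenstra's work \cite{Lenstra} on divisors in residue classes. Our use of variance estimates over all primes at once was also prompted by the recent work \cite{OAI} on pinned distances. Graphs of pairs with a large common divisor are studied by Koukoulopoulos and Maynard \cite{KM} and by Green and Walker \cite{GW}. No result of these papers is needed.

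Suppose that Theorem \ref{thm:main} is false. Replacing $A$ by $-1-A$ does not change $A(A+1)$. So for some $0<\epsilon<1/6$ there is a sequence of sets $A\subset\{2,3,\ldots\}$ with $n=|A|\to\infty$ and
$$|A(A+1)|\leq n^{5/3-\epsilon}.$$
We call such a sequence a \textbf{counterexample}. It remains one if we pass to a subsequence, or to subsets of size $n^{1-o(1)}$ and a smaller $\epsilon$. From now on, implied constants may depend on the sequence but not on $n$, and `with high probability' means with probability $1-o(1)$.

\subsection{Collisions and distances}

\begin{definition}
Two pairs $(a,b)$ and $(a',b')$ form a \textbf{collision} if $a(b+1)=a'(b'+1)$. It is \textbf{trivial} if the pairs are equal. The \textbf{fibre} of a pair is the set of pairs that collide with it. For positive integers $z,z'$ we put
$$d(z,z')=\log\frac{\max(z,z')}{\gcd(z,z')}.$$
\end{definition}

If $z/z'=g/g'$ in lowest terms then $d(z,z')=\log\max(g,g')$. In particular $d(a,a')=d(b+1,b'+1)$ in any collision, and we call this the distance between the two pairs. Let $\ell$ always denote a prime power and $\Lambda$ the von Mangoldt function. Then
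\begin{equation}\label{eq:l1}
2d(z,z')=\sum_\ell\Lambda(\ell)\left|1_{\ell\mid z}-1_{\ell\mid z'}\right|+\int_0^\infty\left|1_{\log z>t}-1_{\log z'>t}\right|dt,
\end{equation}
so $d$ is a metric.

\begin{lemma}\label{lem:gap}
For distinct integers $z,z'\geq2$, both $\gcd(z+1,z'+1)$ and $\gcd(z-1,z'-1)$ are at most $e^{d(z,z')}-1$. In a nontrivial collision,
$$\lcm\big(\gcd(a+1,a'+1),\gcd(b,b')\big)<e^{d(a,a')}.$$
\end{lemma}

\begin{proof}
Write $z/z'=g/g'$ in lowest terms. Each of the first two divisors is coprime to $z$ and divides $z-z'=\gcd(z,z')(g-g')$. It therefore divides the nonzero integer $g-g'$. In a collision, $a/a'$ and $(b'+1)/(b+1)$ are the same fraction $g/g'$, so $\gcd(a+1,a'+1)$ and $\gcd(b,b')$ both divide $g-g'$.
\end{proof}

All our random variables have finite support, and an \textbf{atom} is the probability of a single value. If $W$ is a function of $\xi$, a \textbf{resampling} of $\xi$ given $W$ is a conditionally independent copy of $\xi$ with the same value of $W$.

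\begin{lemma}\label{lem:resample}
Let $\xi'$ be a resampling of $\xi$ given $W$.
\begin{enumerate}
\item[(a)] If $W$ takes at most $N$ values and the atoms of $\xi$ are at most $\theta$, then $\PP(\xi=\xi')\leq N\theta$.
\item[(b)] If $z$ is a function with positive integer values, then $\E\, d(z(\xi),z(\xi'))$ does not increase when $W$ is refined.
\end{enumerate}
\end{lemma}

\begin{proof}
Each value $w$ contributes $\sum_{x:W(x)=w}\PP(\xi=x)^2/\PP(W=w)\leq\theta$ to the probability in (a). For (b), any indicator function $\phi$ satisfies $\E|\phi(\xi)-\phi(\xi')|=2\E\operatorname{Var}(\phi\mid W)$, which does not increase under refinement. Now use (\ref{eq:l1}).
\end{proof}

\subsection{Partition results}

The first partition assigns to each element a popular divisor that is as large as possible.

\begin{lemma}\label{lem:greedy}
Let $m>0$. Suppose that each element $z$ of a finite set $Z$ is given a finite set $\mathcal{D}(z)$ of positive integers containing $1$. There is a function $\gamma$ with $\gamma(z)\in\mathcal{D}(z)$, taking at most $|Z|/m+1$ values, such that for every $g$
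$$\left|\{z\in Z: g\in\mathcal{D}(z),\ \gamma(z)<g\}\right|<m.$$
\end{lemma}

\begin{proof}
Run through the elements $g\geq2$ of $\bigcup_z\mathcal{D}(z)$ in decreasing order. If at least $m$ unassigned elements have $g\in\mathcal{D}(z)$, give all of them the value $g$. At the end, give the value $1$ to the rest. An element with $\gamma(z)<g$ was still unassigned after $g$ had been considered, which gives the bound.
\end{proof}

The second is a standard energy increment, in the manner of Frieze and Kannan \cite{FK}.

\begin{lemma}\label{lem:regular}
Let $\phi=\phi(\xi)$ be a random vector of norm at most $2$ in a real inner product space, and let $\eta>0$. There is a function $W$ of $\xi$, taking $O_\eta(1)$ values, such that the covariance operator $\Sigma_W$ of $\phi$ given $W$ satisfies $\E\|\Sigma_W\|_{\mathrm{op}}\leq\eta$.
\end{lemma}

\begin{proof}
Start with $W$ constant, and write $\mu=\E(\phi\mid W)$. If the conclusion fails, let $y$ be the component of $\phi-\mu$ along a top unit eigenvector of $\Sigma_W$. Then $|y|\leq4$ and $\E y^2>\eta$. Refining $W$ by the sign of $y$ increases $\E\|\mu\|^2$ by at least $(\E|y|)^2\geq\eta^2/16$. This can happen only $O_\eta(1)$ times.
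\end{proof}

We shall let $\eta$ tend to zero so slowly that $W$ takes $n^{o(1)}$ values. By Cauchy--Schwarz, $\E|\langle\phi-\mu,\psi\rangle|=o(1)$ uniformly over bounded random vectors $\psi$ that are independent of $\phi$ given $W$. Hence, if $\phi'$ comes from a resampling given $W$ and $\mathcal{E}$ is any event, then
\begin{equation}\label{eq:regular}
\E\left|\langle\phi,\phi'\rangle-\|\mu\|^2\right|=o(1),\qquad \left\|\E\big((\phi-\mu)1_{\mathcal{E}}\big)\right\|=o(1).
\end{equation}
Two vectors can be treated at once by taking their direct sum.

\section{The case of short collisions}\label{sec:short}

\subsection{Bounding collisions between close elements}

\begin{definition}
Positive integers $z,z'$ are \textbf{close} if $d(z,z')\leq\frac1{10}\log\max(z,z')$.
\end{definition}

\begin{proposition}\label{prop:short}
Fix $\epsilon>0$, and let $A\subset\{2,3,\ldots\}$ run through sets of size $n\to\infty$. No set $\Omega\subseteq A\times A$ of size $(1-o(1))n^2$ can be partitioned into at most $n^{5/3-\epsilon}$ cells with the following property: any two pairs $(a,b),(a',b')$ in one cell collide, with $a,a'$ close if $a>b$, and with $b+1,b'+1$ close if $a<b$.
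\end{proposition}

\begin{proof}
Suppose there is such a partition. We may assume that $a\neq b$ on $\Omega$.

\medskip
\emph{Step 1: close pairs cannot be common in both $A$ and $A+1$.}
Choose an element of $A$ that is close to as many elements as possible, remove those elements as a block, and repeat with what remains. Partition $A+1$ in the same way. By pigeonholing, there are $D_0,D_1$ and a set $A_0\subseteq A$ with $|A_0|\gg n$ such that, for $a\in A_0$ and $i=0,1$, the block of $a+i$ in $A+i$ has size in $(D_in^{-\epsilon/4},D_i]$. By the greedy choice, each element of $A_0+i$ is close to at most $D_i$ elements of $A_0+i$.

If $z$ is close to $c$ then $d(z,c)\leq\frac19\log z$. So if $a>a'$ shared their blocks in both partitions, we would have $d(a,a')\leq\frac29\log a$ and $\gcd(a+1,a'+1)\geq(a+1)^{7/9}$. This contradicts Lemma \ref{lem:gap}. Counting pairs of blocks gives $|A_0|\leq n^{2+\epsilon/2}/(D_0D_1)$, and so
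\begin{equation}\label{eq:DD}
D_0D_1\ll n^{1+\epsilon/2}.
\end{equation}
Some cell contains $\gg n^{1/3+\epsilon}$ pairs from $A_0^2$ with $a>b$, and likewise with $a<b$. Hence $D_0,D_1\geq n^{1/3}$.

\medskip
\emph{Step 2: popular divisors.}
Apply Lemma \ref{lem:greedy} to $A_0$ twice. Using the divisors of $a$ and $m=n^{4/3}/D_1$, we obtain $\gamma_0(a)\mid a$. Using the divisors of $a+1$ and $m=n^{4/3}/D_0$, we obtain $\gamma_1(a)\mid a+1$. Restrict the cells to $A_0^2$, and split them into \emph{subcells} according to the value of $(\gamma_1(a),\gamma_0(b))$. By (\ref{eq:DD}) the number of subcells is
\begin{equation}\label{eq:subcells}
\ll n^{5/3-\epsilon}\cdot D_0D_1n^{-2/3}=o(n^2).
\end{equation}

Given a collision in $A_0$, write $a/a'=(b'+1)/(b+1)=g/g'$ in lowest terms. Call the collision \emph{good} if both of the following hold:
\begin{align}
a,a'\text{ close}&\ \Longrightarrow\ g\leq\gamma_1(b')\text{ and }g'\leq\gamma_1(b),\label{eq:good1}\\
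b+1,b'+1\text{ close}&\ \Longrightarrow\ g\leq\gamma_0(a)\text{ and }g'\leq\gamma_0(a').\label{eq:good2}
\end{align}
There are at most $nD_0$ close pairs $(a,a')$. Such a pair fixes $g$ and $g'$, and then either of $b,b'$ determines the other. So by Lemma \ref{lem:greedy} at most $2n^{7/3}$ collisions violate (\ref{eq:good1}). The same bound holds for (\ref{eq:good2}).

Let $E\subseteq\Omega\cap A_0^2$ be any set with $|E|\gg n^2$. Choose a pair uniformly from $E$ and resample it given its cell. Cells with fewer than $n^{1/3+\epsilon/2}$ elements of $E$ have total probability $o(1)$. In the other cells each collision has probability $\ll n^{-7/3-\epsilon/2}$. Therefore
\begin{equation}\label{eq:whp}
\text{the resulting collision is good and nontrivial with high probability.}
\end{equation}

\emph{Step 3: the divisors are small.}
Suppose that $\gg n$ elements of $A_0$ have $\gamma_1(a)>a^{1/10}$. By (\ref{eq:subcells}), two distinct pairs of such elements, with $a>b$ and $a'>b'$, share a subcell. Say $a>a'$. Then Lemma \ref{lem:gap} gives $\gamma_1(a)\leq\gcd(a+1,a'+1)<a^{1/10}$, a contradiction. The same argument applies to $\gamma_0(b)$, using pairs with $a<b$ and the inequality $(b+1)^{1/10}-1\leq b^{1/10}$. So the set
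$$A_1=\{a\in A_0:\gamma_0(a),\gamma_1(a)\leq a^{1/10}\}$$
has size $\gg n$. For a good collision in $A_1$, the conclusion of either (\ref{eq:good1}) or (\ref{eq:good2}) implies the hypothesis of the other. If the collision lies within a cell then one hypothesis holds, and so both conclusions hold.

\medskip
\emph{Step 4: choosing $E$.}
We claim that there are $t\geq0$ and $E\subseteq\Omega\cap A_1^2$ with $|E|\gg n^2$ such that
\begin{enumerate}
\item[(i)] either $\log\gamma_0(a)\leq t$ throughout $E$, or $\log\gamma_1(b)\leq t$ throughout $E$;
\item[(ii)] $\log\lcm(\gamma_1(a),\gamma_0(b))\geq1.1t$ throughout $E$.
\end{enumerate}
It is enough to find $\gg n^2$ such pairs in $A_1^2$. Let $t_i$ be the $\lceil|A_1|/5\rceil$-th smallest value of $\log\gamma_i$ on $A_1$, counted with multiplicity. If at least a fifth of $A_1$ has $\log\gamma_0\geq1.1t_0$, take $b$ among these elements, take $a$ with $\log\gamma_0(a)\leq t_0$, and put $t=t_0$. If the same is true of $\gamma_1$, argue likewise with $a$ and $b$ interchanged.

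Otherwise there is $A_2\subseteq A_1$ with $|A_2|\geq|A_1|/5$ on which $t_i\leq\log\gamma_i\leq1.1t_i$ for both $i$. Put $t_*=\min(t_0,t_1)$ and $t=1.1t_*$, so that (i) holds on $A_2^2$. Let $x,y,z\in A_2$. Since $\gamma_1(y)$ and $\gamma_0(y)$ are coprime,
$$t_*\leq d(\gamma_1(y),\gamma_0(y))\leq d(\gamma_1(y),\gamma_0(z))+d(\gamma_1(x),\gamma_0(z))+d(\gamma_1(x),\gamma_0(y)).$$
So at least a third of the pairs $(a,b)\in A_2^2$ have $d(\gamma_1(a),\gamma_0(b))\geq t_*/3$. These pairs satisfy (ii), because $\log\lcm(m,m')=\log\min(m,m')+d(m,m')$ and $4/3>1.21$.

\medskip
\emph{Step 5: the contradiction.}
By (i), Step 3 and (\ref{eq:whp}), a uniform pair from $E$ and its resampling given the cell have $0<d(a,a')\leq t$ with high probability. In particular $t>0$. Delete from $E$ every pair that is at distance more than $t$ from at least half of the elements of $E$ in its cell. This removes $o(n^2)$ pairs, and what remains of each cell has diameter at most $2t$. Applying (\ref{eq:whp}) to the new set $E$ gives
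$$\E\, d(a,a')\leq(1+o(1))t.$$
Now resample given the subcell instead. By (\ref{eq:subcells}) and Lemma \ref{lem:resample}(a), the collision is nontrivial with high probability. Lemma \ref{lem:gap} and (ii) then give $\E\, d(a,a')\geq(1.1-o(1))t$. This contradicts Lemma \ref{lem:resample}(b).
\end{proof}

\subsection{Consequences for a counterexample}

\begin{corollary}\label{cor:height}
If there is a counterexample, then there is one in which $\log a=(1+o(1))H$ uniformly for $a\in A$, for some $H\to\infty$.
\end{corollary}

\begin{proof}
Let $M$ be the largest number of elements of $A$ in an interval $[X,X^2]$. If $M\gg n$ along a subsequence, split $[\log X,2\log X]$ into $\lceil\log n\rceil$ equal parts and keep the most popular one.

Otherwise $M=o(n)$. Split $A$ into $L$ runs of consecutive elements, of sizes as equal as possible, where $L\to\infty$ and $L\leq\min(\log n,n/(10M))$. If a whole run lies between $b$ and $a>b$, then $a>b^{1024}\geq(b+1)^{10}$. Let $\Omega$ consist of the pairs whose coordinates are separated by a whole run. Define cells by the value of $a(b+1)$ and the runs containing $a$ and $b$. Within a cell with $a>b$ we have
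$$d(a,a')=d(b+1,b'+1)\leq\log(\max(b,b')+1)\leq\tfrac1{10}\log a,$$
and the case $a<b$ is similar. There are at most $n^{5/3-\epsilon/2}$ cells, contrary to Proposition \ref{prop:short}.
\end{proof}

The next consequence deals with sets whose typical elements are almost coprime. Its proof mixes many elements through a butterfly network.

\begin{corollary}\label{cor:sparse}
In a counterexample as in Corollary \ref{cor:height}, let $a,b$ be independent and uniform in $A$. It is impossible that $\E\log\gcd(a+i,b+j)=o(H)$ for all $i,j\in\{0,1\}$.
\end{corollary}

\begin{proof}
Suppose otherwise, and put $\eta=\epsilon/2$. Call a pair \emph{isolated} if the pairs within distance $H/50$ of it make up less than a proportion $n^{-\eta}$ of its fibre.

It suffices to show that $o(n^2)$ pairs are isolated. Indeed, choose in each fibre a maximal set of non-isolated pairs at mutual distance more than $H/25$. It has at most $n^\eta$ elements. So the non-isolated pairs fall into at most $n^{5/3-\epsilon/2}$ cells of diameter at most $2H/25$, which Proposition \ref{prop:short} forbids.

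Suppose then that a fixed proportion $\rho>0$ of all pairs are isolated. Fix an integer $r>4/(\rho\eta)$. For $\omega\in\{0,1\}^r$ choose $z^0_\omega$ independently, uniform in $A$ if $\omega$ has even weight and uniform in $A+1$ otherwise. In round $t=1,\ldots,r$, go through the edges of the cube in direction $t$. The two numbers on an edge correspond to a pair in $A\times A$, and we replace this by a uniform pair from its fibre. Let $z^t$ be the state after round $t$. Each $z^t$ has the same distribution as $z^0$.

There are $N=r2^{r-1}$ replacements, and each produces a uniformly distributed pair. So with probability at least $\rho/2$, at least $\rho N/2$ of them produce isolated pairs.

Given $t$ and $\omega$, let $I$ be the subcube through $\omega$ in which the first $t$ coordinates vary, and $J$ the one in which the others vary. Replacements preserve products, so
$$\hat z^t_\omega:=\gcd\Big(\prod_{\sigma\in I}z^0_\sigma,\prod_{\sigma\in J}z^r_\sigma\Big)=z^t_\omega\gcd\Big(\prod_{\sigma\in I\setminus\{\omega\}}z^t_\sigma,\prod_{\sigma\in J\setminus\{\omega\}}z^t_\sigma\Big).$$
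Since $I\cap J=\{\omega\}$, the logarithm of the last factor has expectation $o(H)$. Hence with high probability $d(z^t_\omega,\hat z^t_\omega)\leq H/100$ for all $t$ and $\omega$.

Now condition on $z^0$. Fix one of the $n^{2^r}$ candidates for $z^r$, which fixes candidates for all the numbers $\hat z^t_\omega$. Fix also a set of at least $\rho N/2$ replacements. Whatever has happened earlier, each of these has probability at most $n^{-\eta}$ of producing an isolated pair whose first coordinate is within $H/100$ of the corresponding candidate. This is because any two such pairs are within $H/50$ of each other. A union bound gives
$$\rho/2-o(1)\leq2^Nn^{2^r-\eta\rho N/2}.$$
The exponent of $n$ is negative by the choice of $r$, which is a contradiction.
\end{proof}

\section{The case of large common divisors}\label{sec:dense}

Take a counterexample as in Corollary \ref{cor:height}. For finitely supported real vectors indexed by the prime powers, multiplied coordinatewise, write
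$$\int x=\frac1H\sum_\ell\Lambda(\ell)x_\ell,\qquad\langle x,y\rangle=\int xy,\qquad\|x\|^2=\langle x,x\rangle.$$
Let $f(z)=(1_{\ell\mid z})_\ell$, so that $\langle f(z),f(z')\rangle=H^{-1}\log\gcd(z,z')$.

Apply Lemma \ref{lem:regular} to $(f(a),f(a+1))$ with $a$ uniform in $A$. One of the parts has size $n^{1-o(1)}$ and covariance operator of norm $o(1)$. Replace $A$ by this part, keeping the names $A,n,\epsilon$, and put
$$p=\frac1n\sum_{a\in A}f(a),\qquad q=\frac1n\sum_{a\in A}f(a+1).$$
Then $p_\ell+q_\ell\leq1$, and both $\int p$ and $\int q$ are $1+o(1)$. Call a random element of $A$ \textbf{spread} if its atoms are $O(1/n)$. The covariance bound shows that for spread $a$
\begin{equation}\label{eq:spread}
\|\E f(a)-p\|=o(1),\qquad\|\E f(a+1)-q\|=o(1).
\end{equation}

By Corollary \ref{cor:sparse} and Cauchy--Schwarz, $\|p\|$ and $\|q\|$ do not both tend to zero. The arguments below work equally for the shift $-1$, and writing $A(A+1)=A'(A'-1)$ with $A'=A+1$ interchanges $p$ and $q$. We may therefore assume that
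\begin{equation}\label{eq:q}
\|q\|\gg1.
\end{equation}

\subsection{Bounding the density of pairs with large common divisors}

\begin{proposition}\label{prop:copies}
Let $(y,c)$ and $(x,c')$ be random pairs in $A\times A$ with spread coordinates, and with atoms $O(n^{j-2})$ and $O(n^{i-2})$ respectively. Put $u=\E f(\gcd(y,c))$ and $w=\E f(\gcd(x+1,c'))$. If
$$\int(u+w-w^2)\geq1-o(1),$$
then $|A(A+1)|\gg n^{2-i-j}$.
\end{proposition}

\begin{proof}
Suppose that $|A(A+1)|=o(n^{2-i-j})$ along a subsequence. Take the two pairs to be independent, put $s=x(y+1)$, and resample given $W=(s,c,c')$ to obtain $x^*,y^*$. By Lemma \ref{lem:resample}(a), the collision of $(x,y)$ with $(x^*,y^*)$ is nontrivial with high probability. Let $\lambda_\ell$ be the probability that $\ell$ divides $\gcd(x+1,x^*+1)$ or $\gcd(y,y^*)$. We bound $\int\lambda$ from both sides.

The vector $\mu=\E(f(x)\mid W)$ has $\langle\mu,f(s)\rangle=1+o(1)$, while $\|f(s)\|^2=2+o(1)$. So $H^{-1}\E\log\gcd(x,x^*)=\E\|\mu\|^2\geq1/2-o(1)$. Lemma \ref{lem:gap} now gives
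\begin{equation}\label{eq:upper}
\int\lambda\leq H^{-1}\E\, d(x,x^*)+o(1)\leq\frac12+o(1).
\end{equation}

For the lower bound, fix $\ell$ and drop it from the subscripts. Consider the events
$$U=\{\ell\mid y\},\qquad V=\{\ell\mid x+1\},\qquad F=\{s\equiv-1\bmod\ell\}.$$
The event $F$ is determined by $W$. It holds on $U\cap V$, and fails when exactly one of $U,V$ occurs. Thus
$$\lambda=\E\Big(1_F\,\PP(U\cap V\mid W)^2+1_{F^c}\big(\PP(U\setminus V\mid W)^2+\PP(V\setminus U\mid W)^2\big)\Big).$$
Condition on the indicators $1_{\ell\mid c}$ and $1_{\ell\mid c'}$. Then $U$ and $V$ are independent, with probabilities $\alpha=\PP(U\mid1_{\ell\mid c})$ and $\beta=\PP(V\mid1_{\ell\mid c'})$. Put $\rho_0=\alpha\beta$, $\rho_1=\alpha-\rho_0$ and $\rho_2=\beta-\rho_0$, and let $\pi$ be the conditional probability of $F$. By Cauchy--Schwarz, with $0/0$ read as $0$, the conditional value of the expectation above is at least
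\begin{align*}
\frac{\rho_0^2}{\pi}+\frac{\rho_1^2+\rho_2^2}{1-\pi}
&\geq\Big(\rho_0+\sqrt{\rho_1^2+\rho_2^2}\Big)^2\\
&\geq\rho_0^2+\rho_1^2+\rho_2^2+\tfrac75\rho_0(\rho_1+\rho_2)\\
&\geq\alpha^2+\beta^2-\tfrac35\alpha\beta(\alpha+\beta).
\end{align*}
Write $P=\PP(U)$, $Q=\PP(V)$, $r=\PP(\ell\mid c)$ and $r'=\PP(\ell\mid c')$, and put $\kappa=1-\frac35Q$ and $\kappa'=1-\frac35P$. Since $\alpha$ and $\beta$ are independent, we obtain $\lambda\geq\kappa\,\E\alpha^2+\kappa'\,\E\beta^2$.

Now $u=\E(\alpha1_{\ell\mid c})$ and $w=\E(\beta1_{\ell\mid c'})$. Subtracting means and completing the square gives
\begin{align*}
\kappa\,\E\alpha^2&\geq u+\kappa P^2-Pr-\frac{r(1-r)}{4\kappa},\\
\kappa'\,\E\beta^2&\geq(1-P)w+\kappa'Q^2-(1-P)Qr'-\frac{(1-P)^2r'(1-r')}{4\kappa'}.
\end{align*}
Also $(1-P)w\geq w-w^2-P^2/4$. Adding these, we find
\begin{equation}\label{eq:local}
\lambda\geq u+w-w^2-\frac{r+r'}4+\Phi(P,Q,r,r'),
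\end{equation}
where
\begin{align*}
\Phi(P,Q,r,r')={}&\frac{r+r'-P^2}4+\kappa P^2-Pr-\frac{r(1-r)}{4\kappa}\\
&+\kappa'Q^2-(1-P)Qr'-\frac{(1-P)^2r'(1-r')}{4\kappa'}.
\end{align*}

The function $\Phi$ is smooth on $[0,1]^4$, and its gradient vanishes at the origin. So $|\Phi(\mathbf{x})-\Phi(\mathbf{y})|\ll(|\mathbf{x}|+|\mathbf{y}|)|\mathbf{x}-\mathbf{y}|$. By (\ref{eq:spread}) and Cauchy--Schwarz, replacing $(P,Q,r,r')$ by $(p,q,p,p)$ changes $\int\Phi$ by $o(1)$.

At this point $\kappa\geq p$, because $p+q\leq1$. Also $\kappa'\geq1-p$ and $1/\kappa=1+\frac35q+\frac9{25}q^2/\kappa$. Hence
$$\frac{p(1-p)}{4\kappa}\leq\frac{p(1-p)}4\Big(1+\frac35q\Big)+\frac9{100}(1-p)q^2,\qquad\frac{p(1-p)^3}{4\kappa'}\leq\frac{p(1-p)^2}4.$$
Substituting these bounds gives
\begin{align*}
\Phi(p,q,p,p)&\geq\tfrac14(2-p)p^2-(1.15-0.55p)pq+(0.91-0.51p)q^2\\
&\geq(2-p)\left(\tfrac14p^2-\tfrac35pq+\tfrac25q^2\right)\\
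&\geq\tfrac1{100}(p^2+q^2).
\end{align*}
Finally we sum (\ref{eq:local}) over $\ell$. Since $\int(r+r')=2+o(1)$, we get
$$\int\lambda\geq\frac12+\frac{\|q\|^2}{100}-o(1).$$
By (\ref{eq:q}) this contradicts (\ref{eq:upper}).
\end{proof}

\subsection{Passing from products to ratios}

Put $k=2/3-\epsilon$ and $\eta=\epsilon/4$, so that $|A(A+1)|\leq n^{1+k}$. Let $\mathcal{I}$ be the finite set of multiples of $\eta$ in $[0,3]$.

\begin{lemma}\label{lem:ratio}
Let $A_0\subseteq A$ with $|A_0|\gg n$. There are $i\in\mathcal{I}$ and a random pair $(a,b)\in A_0^2$, with spread coordinates and atoms $O(n^{i-2})$, such that $a/(b+1)$ takes at most $n^{1+k-2i+3\eta}$ values.
\end{lemma}

\begin{proof}
Choose $(a,b)$ uniformly from $A_0^2$, and resample given $a(b+1)$ to obtain $(a',b')$. Fibres smaller than $n^{1-k-\eta/4}$ contain $o(n^2)$ pairs in total. So with high probability the collision obtained has probability at most $n^{k-3+\eta/2}$.

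The pairs $(a,b')$ and $(a',b)$ have the same law $\nu$, and the same ratio $v=a/(b'+1)=a'/(b+1)$. Write $\nu(v)$ for the probability of this ratio. The quantity $\nu(a,b')\nu(a',b)/\nu(v)$ sums to at most $1$ over collisions. So with high probability it is at most $n^{\eta/2}$ times the probability of the collision. By symmetry,
$$\nu(a,b')^2\leq\nu(v)n^{k-3+\eta}$$
with probability at least $1/2-o(1)$.

Also $\nu(a,b')>n^{-2-\eta}$ with high probability. So for some $i\in\mathcal{I}$ there is an event of probability $\gg1$ on which the last display holds and $n^{i-2-\eta}<\nu(a,b')\leq n^{i-2}$. On this event $\nu(v)\geq n^{2i-1-k-3\eta}$. The pair $(a,b')$, conditioned on this event, has the required properties.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}

By (\ref{eq:q}) we can fix a constant $0<\delta\leq\|q\|^4/5$. By the covariance bound, all but $o(n)$ elements of $A$ satisfy
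\begin{equation}\label{eq:typical}
\langle f(a+1),q\rangle\geq\|q\|^2/2.
\end{equation}
For these elements let $\mathcal{D}(a)$ be the set of divisors $g$ of $a+1$ with
$$\left\langle f\big((a+1)/g\big),q\right\rangle\geq\delta.$$
This set contains $1$. For each $i\in\mathcal{I}$ put $C_i=2k-1+i+7\eta>0$, and apply Lemma \ref{lem:greedy} with $m=n^{1-C_i}$. We obtain a function $\gamma_i$ taking at most $2n^{C_i}$ values. By pigeonholing there are numbers $t_i$ and a set $A_0$ of $\gg n$ elements satisfying (\ref{eq:typical}) on which
\begin{equation}\label{eq:ti}
t_i\leq H^{-1}\log\gamma_i\leq t_i+\delta^2/2\qquad\text{for all }i\in\mathcal{I}.
\end{equation}

Take $i$ and $(a,b)$ from Lemma \ref{lem:ratio}, passing to a subsequence on which $i$ is constant. Put $h=\gcd(a,b+1)$. Conditionally on each value of $a/(b+1)$, apply Lemma \ref{lem:regular} to the two vectors $f(h)$ and $\sqrt q\,f(b+1)$. This gives a function $W$ of $(a,b)$ that determines $a/(b+1)$ and takes at most $n^{1+k-2i+4\eta}$ values, and for which both vectors satisfy (\ref{eq:regular}).

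Let $(a^*,b^*)$ be a resampling given $W$. We shall bound $\E\, d(a,a^*)$ from above and below.

\subsubsection{The upper bound}

Put $j=1-k-i-\eta$. Let $G$ be the set of values of $(a,a^*)$ that have probability more than $n^{j-2}$, so that $|G|\leq n^{2-j}$. We claim that $(a,a^*)\in G$ with high probability.

Otherwise the event $\mathcal{E}=\{(a,a^*)\notin G\}$ has probability $\gg1$ along a subsequence. Put $h^*=\gcd(a^*,b^*+1)$. Both $a/h$ and $a^*/h^*$ are the numerator of $a/(b+1)$, and so
$$\log\gcd(a,a^*)+\log h=\log a+\log\gcd(h,h^*).$$
With $\mu=\E(f(h)\mid W)$, the estimates (\ref{eq:regular}) and convexity give
$$H^{-1}\E(\log\gcd(h,h^*)\mid\mathcal{E})=\E(\|\mu\|^2\mid\mathcal{E})+o(1)\geq\|\E(f(h)\mid\mathcal{E})\|^2-o(1).$$
So Proposition \ref{prop:copies} applies when $(y,c)$ and $(x,c')$ have the laws of $(a,a^*)$ and $(b,a)$ conditioned on $\mathcal{E}$. It yields $|A(A+1)|\gg n^{2-i-j}=n^{1+k+\eta}$. This is false, and the claim follows.

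Write $a/a^*=(b+1)/(b^*+1)=g/g^*$ in lowest terms, so that $(b+1)/g=\gcd(b+1,b^*+1)$. Let $\phi=\sqrt q\,f(b+1)$ and $\phi^*=\sqrt q\,f(b^*+1)$. By (\ref{eq:typical}) we have $\langle\phi,\sqrt q\rangle\geq\|q\|^2/2$, and $\|\sqrt q\|=1+o(1)$. Thus by (\ref{eq:regular}), with high probability
$$\left\langle f\big((b+1)/g\big),q\right\rangle=\langle\phi,\phi^*\rangle=\|\E(\phi\mid W)\|^2+o(1)\geq\tfrac14\|q\|^4-o(1)\geq\delta.$$
That is, $g\in\mathcal{D}(b)$ with high probability.

The pair $(a,a^*)$ determines $g$, and then $b$ determines $b^*$. So by Lemma \ref{lem:greedy}, the number of quadruples $(a,b,a^*,b^*)$ with $(a,a^*)\in G$, $g\in\mathcal{D}(b)$ and $\gamma_i(b)<g$ is at most
$$|G|\,n^{1-C_i}\leq n^{3-k-6\eta}.$$
With high probability the value of $W$ has probability at least $n^{2i-1-k-5\eta}$. Every quadruple with such a value of $W$ has probability $\ll n^{k-3+5\eta}$. It follows that $g\leq\gamma_i(b)$ with high probability. We always have $d(a,a^*)=\log g+o(H)$ and $d(a,a^*)\ll H$, so (\ref{eq:ti}) gives
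\begin{equation}\label{eq:final}
\E\, d(a,a^*)\leq\big(t_i+\delta^2/2+o(1)\big)H.
\end{equation}

\subsubsection{The lower bound}

Now resample $(a,b)$ given the finer variable $W'=(W,\gamma_i(a))$, obtaining $(a',b')$. Since $W'$ and $a$ determine $b$, Lemma \ref{lem:resample}(a) gives
$$\PP(a=a')\ll n^{1+k-2i+4\eta}\cdot n^{C_i}\cdot n^{i-2}=n^{3k-2+11\eta}=n^{-\epsilon/4}.$$
The vector $\mu'=\E\big(f((a+1)/\gamma_i(a))\mid W'\big)$ has $\langle\mu',q\rangle\geq\delta$, because $\gamma_i(a)\in\mathcal{D}(a)$. As $\|q\|\leq1+o(1)$, we get $\|\mu'\|^2\geq\delta^2-o(1)$. Lemmas \ref{lem:resample}(b) and \ref{lem:gap}, together with (\ref{eq:ti}), therefore give
\begin{align*}
\E\, d(a,a^*)\geq\E\, d(a,a')&\geq\E\log\gcd(a+1,a'+1)-o(H)\\
&=\E\log\gamma_i(a)+H\,\E\|\mu'\|^2-o(H)\\
&\geq\big(t_i+\delta^2-o(1)\big)H.
\end{align*}
This contradicts (\ref{eq:final}). So no counterexample exists, and Theorem \ref{thm:main} is proved. \qed

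\end{document}
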